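\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Outer automorphism groups of two-dimensional Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the outer automorphism group of every two-dimensional Artin group is of type VF, and hence finitely presented.

When the defining graph is $2$-connected, we determine this group up to finite index. It is commensurable with the outer automorphism group of the right-angled Artin group obtained by subdividing every edge of label at least $3$. We deduce explicit generators for a finite index subgroup, a characterisation of the two-dimensional Artin groups with finite outer automorphism group, and the Tits alternative for the outer automorphism groups of all two-dimensional Artin groups.
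\end{abstract}

\noindent\rule{7em}{.4pt}\par
{\small
\noindent 2020 \textit{Mathematics subject classification.} 20F36, 20F28, 20F65, 20E08.

\noindent\textit{Key words.} Artin groups, outer automorphisms, Deligne complex, finiteness properties.\par}

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph with vertex set $S$, in which every edge $\{s,t\}$ carries an integer label $m_{st}\geq 2$. The associated \emph{Artin group} is
$$A_\Gamma=\langle S\mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\text{ for each edge }\{s,t\}\rangle .$$
An edge is \emph{large} if its label is at least $3$. The group is of \emph{large type} if every edge is large, and \emph{right-angled} if none is. We call $\Gamma$ and $A_\Gamma$ \emph{two-dimensional} if the labels $p,q,r$ of each triangle of $\Gamma$ satisfy $\frac1p+\frac1q+\frac1r\leq1$. These are the Artin groups of cohomological dimension at most two \cite{CD95}. They include the large-type groups, and all groups with triangle-free defining graph, whatever the labels.

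A group is of \emph{type VF} if some finite index subgroup has a finite classifying space. Day and Wade proved that $\Out(A_\Gamma)$ is of type VF in the right-angled case \cite{DW19}. Jones proved it for connected large-type graphs under a rigidity hypothesis, which he conjectured always holds \cite{Jon24}. We show that in dimension two no further hypothesis is needed, and that edges of label $2$ may be freely mixed with large ones.

\begin{theorem}\label{introVF}(Theorem \ref{VF})
If $A$ is a two-dimensional Artin group, then $\Out(A)$ is of type VF. In particular, $\Out(A)$ and $\Aut(A)$ are finitely presented.
\end{theorem}

The reason is that the two kinds of Artin group have essentially the same automorphisms. Say that $\Gamma$ is \emph{$2$-connected} if it is connected, has at least three vertices, and has no separating vertex. Let $\widehat\Gamma$ be obtained from $\Gamma$ by subdividing each large edge once and forgetting the labels. Let $R_\Gamma$ be the right-angled Artin group on $\widehat\Gamma$.

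\begin{theorem}\label{introComparison}(Theorem \ref{comparison})
If $\Gamma$ is two-dimensional and $2$-connected, then $\Out(A_\Gamma)$ and $\Out(R_\Gamma)$ have isomorphic finite index subgroups.
\end{theorem}

So, up to finite index, $\Out(A_\Gamma)$ depends only on the underlying graph and on which labels equal $2$. The isomorphism is explicit, and lets us import the theory of right-angled Artin groups. To state some consequences, write $s^\perp$ for the set of $t$ with $m_{st}=2$. Say that $u$ \emph{dominates} $s$ if $u\neq s$, every edge at $s$ has label $2$, and $s^\perp\subseteq u^\perp$. For a large edge $e$, let $z_e$ be the standard generator of the centre of $A_e$.

\begin{corollary}\label{introGenerators}
Let $\Gamma$ be two-dimensional with at least three vertices. If $\Gamma$ is $2$-connected, then a finite index subgroup of $\Out(A_\Gamma)$ is generated by the following automorphisms, each of which fixes the generators not mentioned:
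\begin{enumerate}
\item $s\mapsto su$, where $u$ dominates $s$;
\item conjugation by $s\in S$ of one component of $\Gamma\setminus(\{s\}\cup s^\perp)$;
\item conjugation by $z_e$ of one component of $\Gamma\setminus\{s,t\}$, where $e=\{s,t\}$ is large.
\end{enumerate}
The group $\Out(A_\Gamma)$ is finite if and only if $\Gamma$ is $2$-connected, no vertex dominates another, and none of the graphs in (2) and (3) is disconnected.
\end{corollary}

\begin{corollary}\label{introTits}
If $\Gamma$ is two-dimensional, then each subgroup of $\Out(A_\Gamma)$ is virtually solvable or contains a non-abelian free group. If $\Gamma$ is also $2$-connected, then $\Out(A_\Gamma)$ is residually finite.
\end{corollary}

\subsection{Historical context}

For right-angled Artin groups, generators of the automorphism group were found by Servatius and Laurence \cite{Ser89,Lau95}. Charney, Crisp and Vogtmann studied the triangle-free case by restricting automorphisms to centralisers of generators \cite{CCV07}. That approach led to residual finiteness \cite{CV11}, the Tits alternative \cite{CV11,Hor14} and type VF \cite{DW19}.

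The study of automorphisms of general two-dimensional Artin groups was begun by Crisp, who treated connected, triangle-free graphs of large type \cite{Cri05}; see also \cite{AC23}. Further large-type groups were handled by Vaskou \cite{Vas25}, by Huang, Osajda and Vaskou \cite{HOV24}, and by Blufstein, Martin and Vaskou \cite{BMV24}. Each of these works restricts the shape of the graph or bounds the labels from below. Jones used deformation spaces to prove type VF for connected large-type groups with \emph{rigid chunks} \cite{Jon24}. Under the same hypothesis, he has since computed the virtual cohomological dimension and proved the Tits alternative \cite{Jon26}. The hypothesis is recorded there as known for triangle-free graphs and for labels at least $6$.

All of these results on non-right-angled groups exclude the label $2$. As Jones points out \cite[Section 3]{Jon24}, this label allows transvections, and then chunks need not be sent to parabolic subgroups at all. It also allows partial conjugations along separating subgraphs of any size, so the splittings over vertices and edges no longer account for the automorphisms. When both kinds of label occur, we know of no earlier general result, even on finite generation.

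\subsection{Our methods}

We work with the action of $A_\Gamma$ on its Deligne complex. In Section \ref{secFiniteIndex} we classify the elements whose centraliser contains a non-abelian free group. This gives a finite index subgroup $\Aut^0(A_\Gamma)$ which controls the image of each edge of $\Gamma$. Triangles with labels $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$ need a separate argument, in which we record exponents along the walls of a flat plane, as in \cite{MP21,Vas23}.

In Section \ref{secComparison} we lift each $\varphi\in\Aut^0(A_\Gamma)$ through a natural surjection $R_\Gamma\to A_\Gamma$. There is one obstruction for each cycle of $\Gamma$. The automorphism turns the cycle into a polygon in the Deligne complex, and we study a disc diagram for that polygon. Polygons of this kind, and the use of Gauss--Bonnet to control them, appear in \cite{Vas25,HOV24,BMV24}. The new point is that we need not control all of them. It suffices to treat the cycles which are not consequences of shorter ones, a weighted form of Bowditch's taut loops \cite{Bow98}. For these the Gauss--Bonnet inequality is forced to be an equality. The diagram then consists of one face together with flat squares, and so it lifts to $R_\Gamma$. Right-angled Artin groups on the symbols $s$ and $z_e$ were used for another purpose by Jankiewicz and Schreve \cite{JS22}.

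In Section \ref{secVF} we deal with separating vertices using a tree of cylinders \cite{GL11} and twists \cite{Lev05}, in the spirit of \cite{JMS25,Jon26}. Disconnected graphs are handled with the outer space of a free product \cite{GL07}.

\section{Preliminaries}

Throughout, $\Gamma$ is two-dimensional and $A=A_\Gamma$. Until Section \ref{secVF} we assume that $\Gamma$ is connected and has at least three vertices. We write $C(\cdot)$ for centralisers in $A$, $Z(H)$ for the centre of $H$, $H'$ for its commutator subgroup, and $\iota_g$ for conjugation by $g$.

\subsection{Artin groups}

We identify a subset $X\subseteq S$ with the subgraph it induces, and put $A_X=\gen X$. Conjugates of such subgroups are \emph{parabolic}.

\begin{theorem}\label{parabolic}\cite{vdL83,BP23}
The group $A_X$ is the Artin group of the graph $X$. A parabolic subgroup of $A$ contained in $A_X$ is conjugate in $A_X$ to $A_Y$ for some $Y\subseteq X$.
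\end{theorem}

The \emph{height} is the homomorphism $A\to\Z$ sending each generator to $1$. A \emph{reflection} is a conjugate of a generator. Two generators are conjugate exactly when they are joined by a path of edges with odd labels. For $X\neq\emptyset$, put $X^\perp=\bigcap_{x\in X}x^\perp$. As $\Gamma$ is two-dimensional, $X^\perp$ spans no edge, so $A_{X^\perp}$ is free.

For a large edge $e=\{s,t\}$ of label $m$, the element $z_e$ is $(st)^m$ if $m$ is odd and $(st)^{m/2}$ if $m$ is even.

\begin{lemma}\label{dihedral}
Let $e=\{s,t\}$ be a large edge of label $m$.
\begin{enumerate}
\item $Z(A_e)=\gen{z_e}$, and $A_e/\gen{z_e}$ is $\Z/2*\Z/m$ for $m$ odd and $\Z*\Z/\frac m2$ for $m$ even. Non-central elements have abelian centraliser in $A_e$.
\item For $k\neq0$, the centraliser of $s^k$ in $A_e$ is $\gen s\times\gen{z_e}$. The only reflection in this group is $s$.
\item Only finitely many elements of $\Out(A_e)$ send $s$ to a reflection.
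\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is standard, and the centraliser in (2) is computed in \cite[Lemma 7]{Cri05}. Reflections in $A_e$ are conjugate in $A_e$ to $s$ or $t$. If $r=s^az_e^b$ is one of them, then $s\in\gen{r,z_e}$, so $a=\pm1$. Since $z_e$ has height at least $4$, we get $r=s$.

For (3), $\Out(A_e)$ is finite when $m$ is odd. When $m$ is even, the stabiliser in $\Out(A_e)$ of the conjugacy class of $\gen s$ is finite. See \cite{GHMR00} and \cite[Section 2.1]{Jon24}.
\end{proof}

For an edge $e=\{s,t\}$, put $y_{st}=z_e$ if $e$ is large and $y_{st}=t$ otherwise. Let $Q_s\leq C(s)$ be generated by $s$ and the elements $y_{st}$, for $t$ adjacent to $s$.

\subsection{The Deligne complex}

The \emph{Deligne complex} $\Phi$ is the realisation of the poset of cosets $g\{1\}$, $g\gen s$ and $gA_e$, where $e$ is an edge. These vertices have \emph{rank} $0$, $1$ and $2$. The vertex $gA_e$ has \emph{type} $e$, and inherits the label of $e$; it is \emph{large} if $e$ is. We write $v_e$ for the vertex $A_e$. Let $\Sigma$ be the graph spanned by the vertices of positive rank. An edge of $\Sigma$ with endpoint $g\gen s$ has \emph{type} $s$. The star of the rank $0$ vertex $g$ is the \emph{chamber} $g$. The chamber $1$ meets $\Sigma$ in a subdivided copy of $\Gamma$, which we identify with $\Gamma$. This copy is a strict fundamental domain for $\Sigma$.

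Make each triangle Euclidean, with angle $\pi/2$ at its rank $1$ vertex, angle $\pi/2m$ at its rank $2$ vertex of label $m$, and length $1$ between its vertices of ranks $0$ and $1$. Then $\Phi$ is CAT(0) \cite[Proposition 4.4.5]{CD95}. Every element of $A$ is elliptic or hyperbolic. For $g$ hyperbolic, the union of its axes splits as $\Min(g)=Y\times\R$, and $C(g)$ preserves this splitting and acts by translations on $\R$ \cite[II.6]{BH99}. Here $Y$ is an $\R$-tree, because $\Phi$ has dimension two.

The link of a rank $1$ vertex is a complete bipartite graph with edges of length $\pi/2$. The link of a rank $0$ vertex is $\Gamma$, where an edge of label $m$ has length $\pi-\pi/m$. We call the resulting length $w(c)$ of a closed edge path $c$ in $\Gamma$ its \emph{weight}. An immersed closed path has weight at least $2\pi$. Equality holds exactly for \emph{Euclidean triangles}, with labels $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, and for \emph{squares}, by which we mean $4$-cycles with all labels $2$. Both are induced cycles.

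The following facts are well known; compare \cite{Cri05}.

\begin{lemma}\label{fixed}
\begin{enumerate}
\item For a reflection $r$ and $k\neq0$, the fixed set of $r^k$ is a convex subtree $T_r\subseteq\Sigma$ independent of $k$, called a \emph{standard tree}. Each edge of $T_r$ has stabiliser $\gen r$. The standard trees cover $\Sigma$, and two of them meet in at most one point, a vertex of rank $2$.
\item A non-trivial elliptic element which is not a power of a reflection fixes only one point, a vertex of rank $2$. Each $A_e$ is self-normalising. For $e$ large and $k\neq 0$ we have $C(z_e^k)=A_e$. If $\Gamma$ has a large edge, then $Z(A)=1$.
\item For $s\in S$ and $k\ne0$ we have $C(s^k)=C(s)=\gen s\times F_s$, where the subgroup $F_s$ of elements of height $0$ is finitely generated and free. The group $Q_s$ is the direct product of $\gen s$ and the free group with basis $\{y_{st}\}$. If every edge at $s$ has label $2$, then $C(s)=\gen s\times A_{s^\perp}$.
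\end{enumerate}
\end{lemma}
\begin{proof}
Fixed sets are convex, points outside $\Sigma$ have trivial stabiliser, and the stabiliser of an edge of $\Sigma$ is generated by a reflection. By Lemma \ref{dihedral}, distinct reflections fixing a common vertex have no common non-trivial power. This gives (1) and the first claim of (2). It follows that $v_e$ is the only point fixed by $A_e$, or by $z_e^k$. A central element of $A$ fixes every $v_e$, so it lies in $\gen{z_e}$ for $e$ large and fixes more than one point. This proves (2).

An element of $C(s^k)$ preserves $T_s$, so it normalises $\gen s$, and centralises $s$ by considering heights. The group $C(s)/\gen s\cong F_s$ acts on $T_s$ with trivial edge stabilisers. The stabiliser of $v_{\{s,t\}}$ is infinite cyclic, generated by $y_{st}$, and the other rank $2$ vertices are similar. Edges of $T_s$ in the same $A$-orbit are in the same $C(s)$-orbit, so the action is cocompact. Hence $F_s$ is finitely generated and free. The vertices $v_{\{s,t\}}$ are distinct neighbours of $\gen s$, so the $y_{st}$ generate a free product in $C(s)/\gen s$. If all labels at $s$ are $2$, the translates of the star of $\gen s$ in $T_s$ under $A_{s^\perp}$ cover $T_s$.
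\end{proof}

We will consider planes and disc diagrams mapping to $\Phi$. In such a complex, a \emph{face} is the star of an interior vertex of rank $0$. It maps to a chamber, and its \emph{type} is the closed path in $\Gamma$ given by the link of its centre. A \emph{side} of a face is a pair of consecutive boundary edges through a rank $1$ vertex. A face has angle $\pi/m$ at each of its rank $2$ vertices of label $m$.

Suppose two faces, in chambers $h\neq h'$, share a side of type $s$. Then $h'=hs^k$, and we call $k\neq0$ the \emph{exponent} of the crossing from the first face to the second. The types of the two faces contain a common path $t,s,u$. Consequently:
\begin{equation}\label{adjacent}
\begin{gathered}
\text{if two faces share a side, both types are induced cycles,}\\
\text{and one is a triangle, then the types are equal.}
\end{gathered}
\end{equation}

An immersed path in the link of a rank $2$ vertex also passes through a sequence of chambers, and so has a sequence of exponents.

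\begin{lemma}\label{girth}
Consider a cycle of length $2\pi$ in the link of a vertex of label $m$, with exponents $k_i$, $i\in\Z/2m$.
\begin{enumerate}
\item $k_{i+m}=-k_i$ for all $i$.
\item If $m\geq3$ and $|k_0|\geq2$, then $k_1=\dots=k_{m-1}=\pm1$.
\item Let $m\geq 3$. If $k_1=k_{m-1}=\pm1$, then $k_1=\dots=k_{m-1}$. If $k_1=-k_{m-1}$, then $k_0$ has the same sign as $k_1$.
\end{enumerate}
Moreover, at a large vertex, an immersed path of length $\pi$ in the link joining two edges of one standard tree has all its exponents equal to $\pm1$.
\end{lemma}
\begin{proof}
The cycle gives a trivial word with $2m$ syllables. Part (1) is clear for $m=2$. For $m\geq3$, by \cite[Lemma 3.1]{MP21} the sequence of exponents is a cyclic permutation of $(k,1,\dots,1,-k,-1,\dots,-1)$, with both runs of length $m-1$. So the sign changes exactly twice, at antipodal positions, and any term other than $\pm1$ is next to a sign change. Parts (1)--(3) follow. For the last claim, let $T_r$ be the tree. Apply (2) to the cycle formed by the path and its translate under $r^2$.
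\end{proof}

\subsection{Relative automorphism groups and type VF}

An endomorphism of a group $G$ \emph{acts trivially} on $H\leq G$ if it agrees on $H$ with some $\iota_g$. For a family $\mathcal H$ of subgroups, $\Out(G;\mathcal H^t)$ is the group of outer automorphisms acting trivially on each member of $\mathcal H$. For a set $X$ of elements, $\Out(G;X^t)$ is defined using the subgroups $\gen x$, $x\in X$. If $H$ is self-normalising, the outer automorphisms preserving its conjugacy class map naturally to $\Out(H)$, and the kernel consists of those acting trivially on $H$.

A group is of \emph{type F} if it has a finite classifying space. This property passes to finite index subgroups and extensions. Two-dimensional Artin groups have it \cite{CD95}.

\begin{theorem}\label{DayWade}\cite[Theorem B, in the relative form of Section 5]{DW19}
Let $R$ be a right-angled Artin group, and $\mathcal H$ a family of subgroups each generated by a set of standard generators. Then the subgroup of $\Out(R;\mathcal H^t)$ acting trivially on $H_1(R;\Z/3)$ is of type F.
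\end{theorem}

\begin{theorem}\label{geoghegan}\cite[Theorem 7.3.4]{Geo08}
Suppose that $G$ acts on a contractible CW complex with finitely many orbits of cells. If each cell stabiliser fixes the cell pointwise and is of type F, then $G$ is of type F.
\end{theorem}

\section{A finite index subgroup}\label{secFiniteIndex}

In this section we find a finite index subgroup of $\Aut(A)$ that respects the edges of $\Gamma$. We first have to understand which elements have a big centraliser.

\subsection{Centralisers}

\begin{lemma}\label{freeCentraliser}
Let $X\subseteq S$ span no edge, with $|X|\geq2$. Let $g=x_1^{k_1}\cdots x_n^{k_n}$, where $\{x_1,\dots,x_n\}=X$, each $k_i\neq0$, and $x_i\neq x_{i+1}$ for $i\in\Z/n$. Then $g$ is hyperbolic, $\Min(g)$ contains no large vertex, and
$$C(g)=\gen{g_0}\times A_{X^\perp},$$
where $\gen{g_0}$ is the centraliser of $g$ in the free group $A_X$. Moreover $C(A_X')=A_{X^\perp}$.
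\end{lemma}
\begin{proof}
Put $h_i=x_1^{k_1}\cdots x_i^{k_i}$, extended to $i\in\Z$ by $h_{i+n}=gh_i$. The line $\ell$ through the vertices $h_i$ and $h_i\gen{x_{i+1}}$ is a local geodesic, since non-adjacent vertices of $\Gamma$ are at distance at least $\pi$ in the link. So $\ell$ is an axis of $g$. For each $q\in X^\perp$, the paths $x_i,q,x_{i+1}$ in the chambers $h_i$ span a $g$-invariant flat strip $E_q$ between $\ell$ and a line $\ell_q\subseteq T_q$. Let $M\subseteq\Min(g)$ be the union of the $A_{X^\perp}$-translates of $\ell$ and of the strips $E_q$. It is a connected subcomplex and a union of axes.

Suppose $M\neq\Min(g)$. Then some flat strip $E\subseteq \Min(g)$ meets $M$ exactly in one of its boundary lines. An axis in the interior of $E_q$ has a point with a neighbourhood in $\Phi$ contained in $M$. So does $\ell_q$, as every triangle having an edge on $\ell_q$ lies in some $q^kE_q$. After translating, we may therefore assume that $E$ is bounded by $\ell$. In the link of $h_i$ it gives a path of length $\pi$ from $x_i$ to $x_{i+1}$. This must be $x_i,q_i,x_{i+1}$ with both labels $2$. Looking at the links of the rank $1$ vertices of $\ell$, we see that $q_i=q$ is independent of $i$. Then $q\in X^\perp$ and $E$ overlaps $E_q$, a contradiction.

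So $\Min(g)=M$, which has no large vertex. The axes containing rank $0$ vertices are the $A_{X^\perp}$-translates of $\ell$. An element preserving $\ell$ sends $1$ to some $h_i$, so it lies in $A_X$. This gives the formula for $C(g)$. For the last claim, choose such a $g$ in $A_X'$, and note that no non-trivial power of $g_0$ centralises $A'_X$.
\end{proof}

\begin{proposition}\label{classification}
There is a finite set $\mathcal E$ of non-empty positive words in $S$ with the following property. If $g\neq1$ and $C(g)$ contains a non-abelian free group, then $g$ is conjugate to one of:
\begin{enumerate}
\item a power of a generator, of some $z_e$, or of an element of $\mathcal E$;
\item an element as in Lemma \ref{freeCentraliser}, with $|X^\perp|\geq2$.
\end{enumerate}
In particular, if $g$ has height $0$ then (2) holds.
\end{proposition}
\begin{proof}
For elliptic $g$ this follows from Lemmas \ref{dihedral} and \ref{fixed}. Let $g$ be hyperbolic, with $\Min(g)=Y\times\R$. Let $F$ be the commutator subgroup of a non-abelian free subgroup of $C(g)$. Its elements have height $0$ and act trivially on the factor $\R$. If one of them fixes a point of $Y$, then it fixes a line in $\Phi$, so it is a power of a reflection, and hence trivial. Thus $F$ acts freely on $Y$. Being non-abelian, it has two elements with distinct axes, so $Y$ contains a tripod with infinite legs. We obtain $g$-invariant flat half-planes $\Pi_1,\Pi_2,\Pi_3$ with common boundary an axis $\ell$, any two of which form a flat plane.

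A flat plane in $\Phi$ is a subcomplex, tiled by faces of weight $2\pi$. By \eqref{adjacent}, either all faces in our three planes are squares, or all have the same Euclidean triangle $c$ as their type. The line $\ell$ is a union of edges, each lying in three triangles of $\Pi_1\cup\Pi_2\cup\Pi_3$.

\emph{Squares.} An edge joining vertices of ranks $0$ and $2$ lies in only two triangles of $\Phi$. So $\ell$ is parallel to sides of the squares, and $g$ translates a row of squares. The top and bottom of the row have constant types $q\neq q'$. The sides crossed along the row have types in $\{q,q'\}^\perp$, and consecutive ones differ. Reading the crossings from a chamber $h$ of the row to $gh$ expresses $h^{-1}gh$ in the form (2).

\emph{Triangles.} Each plane now carries the reflection tiling of $c$. We call its reflection lines \emph{walls}. An edge with a rank $0$ endpoint lies in at most two triangles from faces of type $c$, so $\ell$ is a wall. The three faces along a side in $\ell$ lie in distinct chambers $hs^{j_1},hs^{j_2},hs^{j_3}$. We may therefore choose a plane $\Pi=\Pi_a\cup\Pi_b$ in which this side is crossed with an exponent of absolute value at least $2$.

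By Lemma \ref{girth}(1), all crossings of a wall of $\Pi$ in a given direction have the same exponent. Draw $\ell$ horizontally and call the non-horizontal walls \emph{transverse}. We measure exponents upwards for horizontal walls, and from left to right for transverse ones. By Lemma \ref{girth}(2), the transverse walls through a large vertex of $\ell$ have a common exponent, equal to $\pm1$.

Let $m\in\{3,4,6\}$ be the greatest label of $c$, and let $\Lambda$ be the set of vertices of $\Pi$ with label $m$. After choosing an origin, $\Lambda$ is a lattice whose translations preserve the tiling. Every wall meets $\Lambda$, and walls of all $m$ directions pass through each point of $\Lambda$. For $v\in\Lambda$, let $\alpha(v)$ and $\beta(v)$ be the exponents of the first and last transverse walls crossed when passing above $v$ from left to right. These two walls make angle $\pi/m$ with $\ell$, so they meet $\ell$ in points of $\Lambda$. Hence $\alpha(v),\beta(v)\in\{\pm1\}$.

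Let $v$ run along a horizontal wall. Then $\alpha(v)$ and $\beta(v)$ run through two shifts of one sequence, namely the sequence of transverse exponents at the points of $\ell\cap\Lambda$. This sequence is $g$-invariant and so periodic. Thus $\alpha-\beta$ has mean zero along the wall. By Lemma \ref{girth}(3), wherever $\alpha-\beta$ is non-zero it has the sign of the exponent of the horizontal wall. Therefore $\alpha=\beta$. By Lemma \ref{girth}(3) again, every transverse wall through $v$ has exponent $\alpha(v)$. In each of the three tilings, $\Lambda$ is generated by its vectors parallel to transverse walls. So $\alpha$ is constant, and all transverse walls have the same exponent $\pm1$.

Now walk through the faces above $\ell$ that touch it. We cross only transverse walls, so in one of the two directions we read a positive periodic word. Up to a shift, this word is determined by $c$, the type of one side in $\ell$, and the type of the vertex following that side. There are finitely many possibilities, and we let $\mathcal E$ contain a minimal period of each. As $g$ translates this sequence of faces, it is conjugate to a power of an element of $\mathcal E$.
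\end{proof}

\subsection{Rigid and flexible vertices}

\begin{definition}
Let $s\in S$ have valence at least $2$. We call $s$ \emph{flexible} if some vertex dominates it, and then put $U_s=s^{\perp\perp}$. Otherwise $s$ is \emph{rigid}, and $U_s=\{s\}$.
\end{definition}

For flexible $s$, the set $U_s$ consists of $s$ and the vertices dominating it. Each $U_s$ spans no edge, and $U_u\subseteq U_s$ for $u\in U_s$. If $m_{st}=2$ and neither $s$ nor $t$ is a leaf, then $U_s\subseteq U_t^\perp$. A flexible vertex lies on no odd edge, so it is conjugate to no other generator. Theorem \ref{parabolic} therefore gives:
\begin{equation}\label{conjU}
\text{a conjugate of $s$ lying in $A_{U_s}$ is conjugate to $s$ within $A_{U_s}$.}
\end{equation}

\begin{definition}\label{defAut0}
Let $\Aut^0(A)$ be the group of automorphisms $\varphi$ such that:
\begin{itemize}
\item[(A1)] $\varphi(s)$ is conjugate to $s$ for each rigid vertex $s$;
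\item[(A2)] $\varphi$ acts trivially on $A_e$ for each large edge $e$;
\item[(A3)] for each edge $e$ of label $2$ containing no leaf, there is $g\in A$ with $\varphi(A_{U_x})=gA_{U_x}g^{-1}$ for both $x\in e$.
\end{itemize}
Its image in $\Out(A)$ is denoted $\Out^0(A)$.
\end{definition}

\begin{proposition}\label{finiteIndex}
The subgroup $\Aut^0(A)$ has finite index in $\Aut(A)$.
\end{proposition}
\begin{proof}
Call a subgroup \emph{thick} if it is conjugate to $A_X$ with $X=X^{\perp\perp}$ and $|X|,|X^\perp|\geq2$. For example, $A_{U_s}$ is thick when $s$ is flexible. If $g$ is as in Proposition \ref{classification}(2), then Lemma \ref{freeCentraliser} gives $C(C(g)')=A_{X^{\perp\perp}}$. Elements of $A'$ have height $0$. So the thick subgroups are exactly the groups $C(C(g)')$, where $1\neq g\in A'$ and $C(g)$ contains a non-abelian free group. In particular, $\Aut(A)$ permutes them.

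Call $g\neq1$ \emph{isolated} if $C(g)$ contains a non-abelian free group and $C(C(g)')$ does not. By the above, isolated elements are of the form in Proposition \ref{classification}(1). Hence, up to conjugacy, they generate only finitely many commensurability classes of cyclic subgroups, and $\Aut(A)$ permutes these.

Each $z_e$ is isolated. Indeed, a non-trivial $h\in A_e'$ is elliptic of height $0$, so $C(h)$ contains no non-abelian free group. We claim that each rigid $s$ is also isolated. By Lemma \ref{fixed}(3), $C(s)$ contains a non-abelian free group. If all edges at $s$ have label $2$, then $C(C(s)')=A_{s^{\perp\perp}}=\gen s$. Otherwise, take a large edge $e$ at $s$ and an element $y\in C(s)$ moving $v_e$, and put $h=[z_e,y]\in C(s)'$. This is a product of two isometries of $T_s$ fixing only $v_e$ and $yv_e$ respectively. So it has an axis through the large vertex $v_e$. By Proposition \ref{classification} and Lemma \ref{freeCentraliser}, $C(h)$ contains no non-abelian free group. This proves the claim.

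Thus a finite index subgroup of $\Aut(A)$ sends each rigid $s$, and each $z_e$, to an element with a non-trivial power conjugate to a power of the original. Taking centralisers of these powers, it preserves the conjugacy classes of $C(s)$ and $A_e$. The centre of $C(s)$ is $\gen s$, so (A1) holds after passing to a further finite index subgroup. Every large edge has a rigid endpoint. By Lemma \ref{dihedral}(3), we may therefore also arrange (A2).

Let $\mathcal P$ consist of the thick subgroups and the conjugates of $\gen s$ for $s$ rigid. Our subgroup permutes the ordered pairs $(H,K)$ of distinct commuting members of $\mathcal P$. To obtain (A3), it suffices to show that there are finitely many such pairs up to simultaneous conjugacy. If one member is thick, say $H=A_X$, then $K\leq A_{X^\perp}$ by Lemma \ref{freeCentraliser}. By Theorem \ref{parabolic} we can make $K$ standard by conjugating in $A_{X^\perp}$. If $H=\gen r$ and $K=\gen{r'}$ for reflections $r,r'$, then $r'$ is elliptic and preserves $T_r$, so it fixes a point of $T_r$. This point is a rank $2$ vertex, of label $2$ by Lemma \ref{dihedral}(2). Hence $(r,r')$ is conjugate to a pair of generators.
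\end{proof}

\section{Comparison with a right-angled Artin group}\label{secComparison}

In this section $\Gamma$ is $2$-connected. Write $R=R_\Gamma$, and let $\hat z_e$ be the vertex of $\widehat\Gamma$ subdividing a large edge $e$. There is a surjection
$$p\colon R\to A,\qquad s\mapsto s,\quad \hat z_e\mapsto z_e .$$
With all labels equal to $2$, the graph $\widehat\Gamma$ is triangle-free and $2$-connected. So $\Out^0(R)$ is defined, and has finite index in $\Out(R)$ by Proposition \ref{finiteIndex}. Theorem \ref{introComparison} is contained in the following statement.

\begin{theorem}\label{comparison}
The map $p$ induces an isomorphism $\Out^0(R)\to\Out^0(A)$. An element of $\Out^0(R)$ fixes the conjugacy class of $s\in S$ if and only if its image does.
\end{theorem}

The main task is surjectivity. We prepare for it with two subsections on disc diagrams.

\subsection{Polygons}

A \emph{polygon} is a closed path $\gamma$ in $\Sigma$ divided into geodesic \emph{segments}, each lying in a standard tree and joining vertices of rank $2$. The division points are its \emph{corners}. Its \emph{weight} $w(\gamma)$ is the sum of $\pi-\pi/m$ over the labels $m$ of the corners. A closed edge path of $\Gamma\subseteq\Sigma$ is a polygon with corners at the midpoints of its edges, and the two notions of weight agree. Let $N_k$ be the normal subgroup of $\pi_1(\Sigma)$ generated by all $A$-translates of closed edge paths of $\Gamma$ of weight less than $k$.

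A polygon is \emph{reduced} if its segments are non-degenerate and consecutive segments lie in distinct standard trees. Such a polygon has no backtracking. By van Kampen's lemma it bounds a \emph{reduced disc diagram} (see \cite{MW02}). This is a finite contractible planar complex $D$, with a combinatorial map to $\Phi$ which is an immersion on each vertex link. All rank $0$ vertices of $D$ are interior, so each triangle of $D$ lies in exactly one face. In $\pi_1(\Sigma)$, the polygon is a product of conjugates of the boundaries of the faces. The weight $w(F)$ of a face is the weight of its type, and is at least $2\pi$.

\begin{lemma}\label{GaussBonnet}
Let $D$ be a reduced disc diagram for a reduced polygon $\gamma$. Then
$$\sum_{F}\bigl(w(F)-2\pi\bigr)\leq w(\gamma)-2\pi,$$
where the sum is over the faces of $D$. If equality holds, then $D$ is a disc and:
\begin{enumerate}
\item the angle at each interior vertex of positive rank is $2\pi$;
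\item the angle at each corner of $\gamma$ of label $m$ is $\pi/m$;
\item the angle at every other boundary vertex is $\pi$.
\end{enumerate}
Consequently, every polygon of weight less than $k$ lies in $N_k$.
\end{lemma}
\begin{proof}
For a vertex $v$ of $D$ with link $L$ of total length $|L|$, put $\kappa(v)=2\pi-\pi\chi(L)-|L|$. Then $\sum_v\kappa(v)=2\pi$ \cite[Theorem 4.6]{MW02}. The centre of a face $F$ contributes $2\pi-w(F)$. The other interior vertices have $\kappa\leq0$, since $\Phi$ is CAT(0). A boundary vertex visited $j$ times by $\gamma$ has $\kappa=(2-j)\pi-|L|$, which is non-positive if $j\geq2$. If $j=1$, then $L$ is a path between the incoming and outgoing directions of $\gamma$. So $|L|\geq\pi/m$ at a corner of label $m$, and $|L|\geq\pi$ elsewhere. Summing gives the inequality.

Suppose equality holds. Then each vertex with $j\geq2$ has $j=2$ and $|L|=0$. It lies in the interior of a maximal arc of edges belonging to no triangle. An endpoint of that arc would be a backtrack of $\gamma$, or would have $j\geq3$, or $j=2$ and $|L|>0$. So there is no such vertex, $D$ is a disc, and (1)--(3) follow.

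By deleting corners, any polygon can be made reduced or trivial without changing its homotopy class or increasing its weight. The inequality then shows that each face has weight at most that of the polygon. This gives the last claim.
\end{proof}

\subsection{Taut cycles}

A closed edge path $c$ in $\Gamma$ is \emph{taut} if it does not lie in the normal subgroup of $\pi_1(\Gamma)$ generated by the closed paths of smaller weight. By induction on weight, taut paths normally generate $\pi_1(\Gamma)$. A taut path is an induced cycle. Indeed, a repeated vertex would split it into two lighter paths. So would a chord, since one edge has length less than $\pi$ and any two edges have total length at least $\pi$.

Fix $\varphi\in\Aut^0(A)$. For each $s\in S$, choose a conjugate $r_s$ of $s$ in $\varphi(A_{U_s})$. If $s$ is rigid then $r_s=\varphi(s)$. The reflections $r_s$ are distinct, because distinct conjugate generators are rigid. For each edge $e$ we choose $g_e\in A$ with
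\begin{equation}\label{ge}
g_exg_e^{-1}=r_x\quad\text{and}\quad g_eA_{U_x}g_e^{-1}=\varphi(A_{U_x})\qquad\text{for both }x\in e.
\end{equation}
For large $e$, the element given by (A2) will do. For $e=\{s,t\}$ of label $2$, take the element given by (A3). By \eqref{conjU}, we can correct it by elements of the commuting groups $A_{U_s}$ and $A_{U_t}$ so that \eqref{ge} holds.

Let $c$ be a cycle of $\Gamma$. We obtain a polygon $\gamma_c$ with a corner $g_ev_e$ for each edge $e$ of $c$, and a segment in $T_{r_s}$ for each vertex $s$ of $c$. Its corners have distinct types, so it is reduced. Also $w(\gamma_c)=w(c)$.

\begin{lemma}\label{tautImage}
If $c$ is taut of weight $k$, then $\gamma_c\notin N_k$.
\end{lemma}
\begin{proof}
We construct a map $f\colon\Sigma\to\Sigma$ playing the role of $\theta=\varphi^{-1}$. For a reflection $r=gsg^{-1}$, put $H(r)=gA_{U_s}g^{-1}$. This depends only on $r$. For rigid $s$ it is $\gen r$. For flexible $s$, the vertex $s$ is determined by $r$, and $C(s)=\gen s\times A_{s^\perp}$ normalises $A_{U_s}$. For every reflection $r$, choose a conjugate $r^*$ of $r$ in $\theta(H(r))$. Since $H(r_s)=\varphi(A_{U_s})$, we can and do take $r_s^*=s$.

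Let $v$ be a vertex of rank $2$. We claim that there is a vertex $v^*$ of the same label such that $v\in T_r$ implies $v^*\in T_{r^*}$. If $v$ is large, then $r^*=\theta(r)$ for all reflections $r$ fixing $v$. We take $v^*$ to be the vertex fixed by the image under $\theta$ of the stabiliser of $v$. If $v$ has type $\{s,t\}$ and label $2$, it is fixed by exactly two reflections $r_1,r_2$. By (A3) for $\theta$ and by \eqref{conjU}, the pair $\{r_1^*,r_2^*\}$ is conjugate to $\{s,t\}$. We take $v^*$ to be its fixed point.

Standard trees are contractible and meet only at rank $2$ vertices. So $v\mapsto v^*$ extends to a continuous map $f\colon\Sigma\to\Sigma$ with $f(T_r)\subseteq T_{r^*}$ for all $r$. Up to homotopy, $f$ sends each polygon to a polygon of the same weight. By Lemma \ref{GaussBonnet}, it sends loops in $N_k$ to loops in $N_k$. Moreover, $f(\gamma_c)$ is homotopic to $c$, because $r_s^*=s$. If $\gamma_c\in N_k$, then $c\in N_k$. Projecting to $\Sigma/A=\Gamma$ then shows that $c$ is not taut.
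\end{proof}

\begin{proposition}\label{diagram}
Let $c$ be taut, and let $D$ be a reduced disc diagram for $\gamma_c$. Then equality holds in Lemma \ref{GaussBonnet}. The type of each face of $D$ is an induced cycle, and at most one face is not a square.
\end{proposition}
\begin{proof}
Let $k=w(c)$. By Lemma \ref{tautImage}, the boundary of some face $F_0$ is not in $N_k$. Hence $w(F_0)\geq k$. By Lemma \ref{GaussBonnet}, $w(F_0)=k$, all other faces have weight $2\pi$, and equality holds. The type of $F_0$ is taut, since otherwise its boundary would lie in $N_k$. So all types are induced cycles.

If no face is a triangle, then all faces other than $F_0$ are squares. Suppose some face is a triangle. Any two faces of the disc $D$ are joined by a chain of faces sharing sides. By \eqref{adjacent}, all faces have the same type, and the types of the corners of $\gamma_c$ show that this type is $c$. If $k>2\pi$, then $F_0$ is the only face. It remains to show that $D$ has only one face when $c$ is a Euclidean triangle.

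In this case $D$ is itself a flat triangle, carrying part of the reflection tiling of $c$. Consider a wall of this tiling that crosses the interior of $D$. By Lemma \ref{girth}(1), its exponent is constant. It ends in the interiors of two different segments of $\gamma_c$, and cannot be perpendicular to both. So one of its ends is a large vertex, and its exponent is $\pm1$ by the last part of Lemma \ref{girth}.

Let $h$ be the chamber of one face. Then all faces lie in chambers of the coset $hA_c$. Every vertex $s$ of $c$ lies on a large edge, so $r_s=\varphi(s)$. This reflection fixes a side of a face, so $\varphi(A_c)\leq hA_ch^{-1}$. The same reasoning applies to $\varphi^{-1}$, giving $\varphi^{-1}(A_c)\leq h'A_ch'^{-1}$ for some $h'$. With $g=\varphi(h')h$, we obtain
$$A_c\leq\varphi(h')\varphi(A_c)\varphi(h')^{-1}\leq gA_cg^{-1}.$$
The proper parabolic subgroups of $A_c$ have fixed points in $\Phi$, and $A_c$ does not. By Theorem \ref{parabolic}, both inclusions are equalities. Thus the three elements $h^{-1}r_sh$ generate $A_c$, and their images generate the Euclidean Coxeter group $W_c$.

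Send the face in the chamber $ha$ to the tile of the Coxeter plane indexed by the image of $a$ in $W_c$. All exponents in $D$ are odd, so this defines a local isometry. It maps $D$ isometrically onto a triangle with the same angles as a tile. The images of the $h^{-1}r_sh$ are the reflections in the sides of this triangle, which is therefore a fundamental domain for the group they generate. That group is $W_c$, so $D$ is a single face.
\end{proof}

\subsection{Lifting automorphisms}

Let $\widetilde Q_s$ be the centraliser of $s$ in $R$. It is generated by the star of $s$ in $\widehat\Gamma$. By Lemma \ref{fixed}(3), $p$ maps $\widetilde Q_s$ isomorphically onto $Q_s$. For an edge $e=\{s,t\}$, let $\widetilde Z_e$ be $\gen{\hat z_e}$ if $e$ is large and $\gen{s,t}$ otherwise. It lies in $\widetilde Q_s\cap\widetilde Q_t$, and maps isomorphically onto $Z(A_e)=C(A_e)$. We keep the automorphism $\varphi$ and the elements $g_e$ from \eqref{ge}.

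\begin{lemma}\label{liftCycle}
Let $c$ be taut. Then the elements $g_e$, for $e$ an edge of $c$, have preimages $\tilde g_e\in R$ such that $\tilde g_e^{-1}\tilde g_{e'}\in\widetilde Q_s$ whenever $e,e'$ are the two edges of $c$ at a vertex $s$.
\end{lemma}
\begin{proof}
Take $D$ as in Proposition \ref{diagram}. Only one face has large vertices, and they have distinct types. So the angle at a large vertex of $D$ is $\pi/m$, and every large vertex is a corner of $\gamma_c$. All other rank $2$ vertices of $D$ have label $2$.

Let $h_F$ be the chamber of a face $F$. We claim that there are preimages $\tilde h_F\in R$ such that $\tilde h_{F'}=\tilde h_Fx^k$ whenever the crossing from $F$ to $F'$ has type $x$ and exponent $k$. As $D$ is a disc, it suffices to check consistency around each interior vertex of rank $2$. There the crossings spell a word $x^ay^bx^{-a}y^{-b}$ with $m_{xy}=2$, which is trivial in $R$.

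Let $F_e$ be the unique face at the corner $g_ev_e$. Consider the segment of $\gamma_c$ in $T_{r_s}$, running from $g_ev_e$ to $g_{e'}v_{e'}$. Each rank $2$ vertex in its interior has label $2$ and lies in two faces. So all edges of the segment have the same type $x$, and consecutive faces along it differ by a power of an element of $x^\perp$. Since $x\in e\cap e'$, we have $x=s$. It follows that
$$\tilde h_{F_e}^{-1}\tilde h_{F_{e'}}\in\widetilde Q_s\qquad\text{and}\qquad h_{F_e}sh_{F_e}^{-1}=r_s .$$
The second equation holds for both endpoints $s$ of $e$. So $h_{F_e}^{-1}g_e$ centralises $A_e$, and has a preimage $a_e\in\widetilde Z_e$. Put $\tilde g_e=\tilde h_{F_e}a_e$.
\end{proof}

\begin{lemma}\label{liftAll}
The elements $g_e$, for $e$ an edge of $\Gamma$, have preimages $\tilde g_e\in R$ such that $\tilde g_e^{-1}\tilde g_{e'}\in\widetilde Q_s$ whenever $e$ and $e'$ share the vertex $s$.
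\end{lemma}
\begin{proof}
Let $e\neq e'$ be edges at $s$. As $\Gamma$ is $2$-connected, some cycle contains both. In $H_1(\Gamma;\Z/2)$ this cycle is a sum of taut cycles, each containing zero or two edges at $s$. So $e$ and $e'$ are joined by a chain of edges at $s$ in which consecutive edges lie on a common taut cycle. By Lemma \ref{liftCycle}, $g_e^{-1}g_{e'}\in Q_s$.

For each $s$, put $g_s=g_e$ for one chosen edge $e$ at $s$. In the barycentric subdivision of $\Gamma$, label the edge from $s$ to the midpoint of $e$ by the unique preimage of $g_s^{-1}g_e$ in $\widetilde Q_s$. Multiplying labels along paths defines a homomorphism $\pi_1(\Gamma)\to R$. By Lemma \ref{liftCycle} it kills each taut cycle, so it is trivial. Choose a preimage of one $g_e$, and define the others by multiplying along paths.
\end{proof}

For $X\subseteq S$, write $R_X=\gen X\leq R$. The map $p$ is injective on each $R_{U_s}$. For flexible $s$ it is also injective on $R_{U_s}\times R_{s^\perp}$, by Theorem \ref{parabolic}. Call an endomorphism $\psi$ of $R$ \emph{admissible} if:
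\begin{itemize}
\item[(B1)] $\psi(s)$ is conjugate to $s$ for each rigid vertex $s$ of $\Gamma$;
\item[(B2)] $\psi$ acts trivially on $\gen{s,t,\hat z_e}$ for each large edge $e=\{s,t\}$;
\item[(B3)] for each edge $e$ of $\Gamma$ of label $2$, there is $g\in R$ with $\psi(R_{U_x})=gR_{U_x}g^{-1}$ for both $x\in e$.
\end{itemize}
Compositions of admissible endomorphisms are admissible.

\begin{lemma}\label{admissible}
The flexible vertices of $\widehat\Gamma$ are those of $\Gamma$, with the same sets $U_s$. The admissible automorphisms of $R$ are the elements of $\Aut^0(R)$. Each of them induces an element of $\Aut^0(A)$.
\end{lemma}
\begin{proof}
Let $e=\{s,t\}$ be large. As $\Gamma$ is two-dimensional, $\hat z_e$ is the only common neighbour of $s$ and $t$ in $\widehat\Gamma$. So $\hat z_e$ is rigid and dominates no vertex. A vertex dominating $s$ in $\widehat\Gamma$ would be adjacent to $\hat z_e$, and so equal to $t$. Since $s$ has another neighbour, this is impossible. The vertices on no large edge have the same neighbours in both graphs. This proves the first claim, and shows that admissible automorphisms lie in $\Aut^0(R)$.

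Conversely, let $\psi\in\Aut^0(R)$. Only (B2) needs proof. We may assume that $\psi$ fixes $\hat z_e$, so it preserves the centraliser $R_e\times\gen{\hat z_e}$. As $\psi(s)$ and $\psi(t)$ are conjugate to $s$ and $t$, it preserves the free group $R_e$ of rank two, and acts trivially on its abelianisation. By a classical theorem of Nielsen, it acts on $R_e$ as an inner automorphism.

Finally, $\ker p$ is normally generated by elements of the subgroups in (B2). So $\Aut^0(R)$ preserves it, and (B1)--(B3) give (A1)--(A3).
\end{proof}

\begin{lemma}\label{uniqueness}
Let $\psi$ be an admissible endomorphism of $R$, with $p\psi=\iota_gp$ for some $g\in A$. Then $\psi$ is an inner automorphism.
\end{lemma}
\begin{proof}
We may assume that $g=1$. For each edge $e$ of $\Gamma$ we find $b_e\in R$ such that $\psi=\iota_{b_e}$ on $R_e$ and on $\widetilde Z_e$. For large $e$ this is (B2). Otherwise, take $b_e$ from (B3). For $x\in e$, the element $b_e^{-1}\psi(x)b_e\in R_{U_x}$ maps to a conjugate of $x$. By \eqref{conjU} it is conjugate to $x$ in $R_{U_x}$, and we correct $b_e$ accordingly.

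Now $p(b_e)$ centralises $A_e$. After multiplying $b_e$ by an element of $\widetilde Z_e$, we have $p(b_e)=1$. If $e$ and $e'$ share a vertex $s$, then $b_e^{-1}b_{e'}\in\widetilde Q_s\cap\ker p=\{1\}$. So all the $b_e$ are equal, and $\psi$ is inner.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
By Lemmas \ref{admissible} and \ref{uniqueness}, the map $\Out^0(R)\to\Out^0(A)$ is defined and injective. Given $\varphi\in\Aut^0(A)$, take $\tilde g_e$ as in Lemma \ref{liftAll}. For $s\in S$ and an edge $e$ at $s$, let $\psi(s)$ be the unique preimage of $\varphi(s)$ in $\tilde g_eR_{U_s}\tilde g_e^{-1}$. This does not depend on $e$, since $\widetilde Q_s$ normalises $R_{U_s}$. For a large edge $e$, put $\psi(\hat z_e)=\tilde g_e\hat z_e\tilde g_e^{-1}$.

If $s$ is rigid, then $\psi(s)=\tilde g_es\tilde g_e^{-1}$. If $m_{st}=2$, then $R_{U_s}$ and $R_{U_t}$ commute. So $\psi$ respects the defining relations of $R$. It is an endomorphism satisfying (B1), (B2) and $p\psi=\varphi p$.

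To check (B3), let $e=\{s,t\}$ have label $2$, and let $u\in U_s$. Then $e'=\{u,t\}$ is an edge, and $U_u\subseteq U_s\subseteq t^\perp$. As $\tilde g_e^{-1}\tilde g_{e'}\in\widetilde Q_t$, the element $\tilde g_e^{-1}\psi(u)\tilde g_e$ lies in $\widetilde Q_t$. Its image $g_e^{-1}\varphi(u)g_e$ lies in $A_{U_s}$, by \eqref{ge}. Since $p$ is injective on $\widetilde Q_t\geq R_{U_s}$, the element lies in $R_{U_s}$. Hence $\psi(R_{U_s})\leq\tilde g_eR_{U_s}\tilde g_e^{-1}$. Applying $p$ shows that this is an equality. The same holds for $t$, so $\psi$ is admissible.

Let $\psi'$ be constructed in the same way from $\varphi^{-1}$. By Lemma \ref{uniqueness}, both $\psi\psi'$ and $\psi'\psi$ are inner. So $\psi$ is an automorphism, and $\psi\in\Aut^0(R)$ induces $\varphi$.

The last claim of the theorem is automatic for rigid $s$. For flexible $s$, the element $\psi(s)$ is conjugate into $R_{U_s}$, and the claim follows from \eqref{conjU}.
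\end{proof}

\section{Type VF for outer automorphism groups}\label{secVF}

We now allow $\Gamma$ to be any two-dimensional defining graph.

\begin{theorem}\label{VF}
The group $\Out(A)$ is of type VF.
\end{theorem}
\begin{proof}
Suppose first that $\Gamma$ is connected. If it has at most two vertices, then $\Out(A)$ is finite, virtually cyclic or $\mathrm{GL}_2(\Z)$ \cite{GHMR00}. If it is $2$-connected, apply Theorems \ref{comparison} and \ref{DayWade}. If it has a separating vertex, the result is Proposition \ref{separating}. The disconnected case follows from the connected one by Proposition \ref{disconnected}.
\end{proof}

Since $Z(A)$ is finitely generated, $A/Z(A)$ is finitely presented. So $\Aut(A)$ is finitely presented too, which completes the proof of Theorem \ref{introVF}.

\subsection{Separating vertices}

Let $\Gamma$ be connected with a separating vertex. A \emph{block} is a maximal $2$-connected subgraph, or an edge lying on no cycle. The blocks and separating vertices form a tree. This decomposes $A$ as a tree of groups, with vertex groups $A_B$ and $\gen s$, and edge groups $\gen s$. Let $T_0$ be the Bass--Serre tree. Each $A_B$ is non-cyclic, so it fixes a unique vertex of $T_0$ and is self-normalising.

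Let $\mathcal B$ be the set of blocks other than the edges of label $2$ containing a leaf. Let $\mathcal O\leq\Out(A)$ consist of the classes which fix the conjugacy class of each separating vertex, preserve the conjugacy class of $A_B$ for each $B\in\mathcal B$, and act trivially on $A_B$ when $B\in\mathcal B$ is an edge.

\begin{lemma}\label{blocks}
The subgroup $\mathcal O$ contains $\Out^0(A)$, and so has finite index.
\end{lemma}
\begin{proof}
Let $\varphi\in\Aut^0(A)$. A dominated vertex does not separate, so separating vertices are rigid. The conditions on vertices and edges therefore follow from (A1)--(A3).

Let $B$ be a $2$-connected block. For $s\in B$ we have $U_s\subseteq B$, since a vertex dominating $s$ has two neighbours in $B$. So for each edge $e$ of $B$, the non-cyclic group $\varphi(A_e)$ is conjugate into $A_B$. It fixes a unique vertex $x_e$ of $T_0$. Suppose that an edge $\epsilon$ of $T_0$ separates two of the vertices $x_e$. This divides the edges of $B$ into two non-empty classes. As $B$ is $2$-connected, at least two vertices $s,s'$ meet edges of both classes. Then $\varphi(\gen{s,s'})$ fixes $\epsilon$, which is impossible as it is not cyclic. So all the $x_e$ are equal, and $\varphi(A_B)$ is conjugate into $A_B$. The same holds for $\varphi^{-1}$. Since $A_B$ fixes only one vertex, $\varphi(A_B)$ is conjugate to $A_B$.
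\end{proof}

We next pass to the tree of cylinders \cite{GL11}. For each reflection $r$ conjugate to a separating vertex, let $Y_r\subseteq T_0$ be the subtree fixed by $r$. Each edge of $T_0$ lies in exactly one $Y_r$, and two of these subtrees can only meet at a vertex coming from a block. So the bipartite graph joining each $Y_r$ to the block vertices it contains is a tree. A vertex coming from a block outside $\mathcal B$ lies in only one $Y_r$. Delete these vertices, and call the resulting tree $T$.

The vertex stabilisers of $T$ are the conjugates of the groups $A_B$, for $B\in\mathcal B$, and $C(s)$, for $s$ separating. They generate $A$, so the finite graph $T/A$ is a tree. The group $C(s)$ has centre $\gen s$, and is therefore self-normalising.

Let $\mathcal H_s$ consist of $\gen s$ and representatives of the $C(s)$-conjugacy classes of stabilisers of edges of $T$ at $Y_s$. The free group $F_s$ acts on $Y_s$ with trivial edge stabilisers. So the stabilisers of suitable orbit representatives of vertices form a system of free factors of $F_s$. We can thus choose the representatives, and a basis of $F_s$, so that $C(s)=\gen s\times F_s$ is a right-angled Artin group in which each member of $\mathcal H_s$ is generated by standard generators.

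For a $2$-connected block $B$, let $X_B$ be the set of separating vertices of $\Gamma$ in $B$. Two reflections of $A_B$ which are conjugate in $A$ are conjugate in $A_B$. This follows from Theorem \ref{parabolic}, because an embedded path between vertices of $B$ stays in $B$. Restriction therefore gives homomorphisms
$$\rho_1\colon\mathcal O\to\prod_{B}\Out(A_B;X_B^t),\qquad \rho_2\colon\mathcal O\to\prod_{s}\Out(C(s)).$$
Here $B$ runs over the $2$-connected blocks, and $s$ over the separating vertices up to conjugacy.

\begin{lemma}\label{filtration}
The map $\rho_1$ is surjective, and $\rho_2(\ker\rho_1)=\prod_s\Out(C(s);\mathcal H_s^t)$. The group $K=\ker\rho_1\cap\ker\rho_2$ is finitely generated and free abelian.
\end{lemma}
\begin{proof}
In a tree of groups, consider an automorphism of a vertex group acting trivially on each incident edge group. It extends to an automorphism of the whole group, acting by a conjugation on each branch at that vertex. Applying this to $T_0$ shows that $\rho_1$ is onto. Applying it to $T$ shows that $\rho_2(\ker\rho_1)$ contains the stated product.

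Conversely, let $\varphi$ represent an element of $\ker\rho_1$, with $\varphi(s)=s$. On the stabiliser of a block vertex of $T$ in $Y_s$, it agrees with some $\iota_g$. This stabiliser contains $s$, so $g\in C(s)$. Hence $\varphi|_{C(s)}$ acts trivially on the members of $\mathcal H_s$.

Now fix a strict fundamental domain in $T$, with vertex groups $G_v$ and edge groups $G_\epsilon$. Write each edge as $\epsilon=(u,v)$, where $G_u=C(r)$ and $v$ is a block vertex. Then $G_\epsilon$ is the product of $\gen r$ and a non-trivial free factor of the free part of $C(r)$. It follows that $C(G_\epsilon)=Z(G_\epsilon)$, and that this group is $\gen r$ or $\gen r\times\Z$.

If $[\varphi]\in K$, then $\varphi=\iota_{g_v}$ on each $G_v$, where $g_v$ is unique up to $Z(G_v)$. Put $t_\epsilon=g_u^{-1}g_v\in Z(G_\epsilon)$. These elements are additive under composition, and $\varphi$ is inner exactly when the $g_v$ can all be chosen equal. So $K$ embeds in the cokernel of the coboundary map
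$$\delta\colon\bigoplus_vZ(G_v)\to\bigoplus_\epsilon Z(G_\epsilon).$$
It remains to check that this cokernel is torsion-free. Suppose that $\delta(a)$ is divisible by $n$. We show that each $a_v$ is too. If $v$ comes from a $2$-connected block, then $Z(G_v)=1$, by Lemma \ref{fixed}(2) or because the block is right-angled with no vertex adjacent to all others. If $v$ comes from a large edge $e$, then $Z(G_v)$ is generated by a conjugate of $z_e$, and maps isomorphically to $Z(G_\epsilon)/\gen r$ for each incident $\epsilon$. If $v$ comes from an edge of label $2$, it has two incident edges, and $Z(G_v)\cong\Z^2$ maps isomorphically to the sum of the two quotients $Z(G_\epsilon)/\gen r$. So $a_v$ is divisible by $n$ at every block vertex. The same then follows at the other vertices, since $Z(G_u)=\gen r$ is a direct factor of $Z(G_\epsilon)$. (If there are no edges, then $K$ is trivial.)
\end{proof}

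\begin{proposition}\label{separating}
If $\Gamma$ is connected and has a separating vertex, then $\Out(A)$ is of type VF.
\end{proposition}
\begin{proof}
By Theorem \ref{comparison}, $\Out(A_B;X_B^t)$ is commensurable with the corresponding relative group of the right-angled Artin group on $\widehat B$. By Theorem \ref{DayWade}, the target of $\rho_1$ thus has a finite index subgroup $P$ of type F. Let $\mathcal O_1$ consist of the elements of $\rho_1^{-1}(P)$ which act trivially, through $\rho_2$, on each $H_1(C(s);\Z/3)$. It has finite index in $\Out(A)$, and we have a series
$$1\leq K\leq\mathcal O_1\cap\ker\rho_1\leq\mathcal O_1 .$$
The first factor is of type F by Lemma \ref{filtration}. The second is of type F by Lemma \ref{filtration} and Theorem \ref{DayWade}. The third has finite index in $P$. So $\mathcal O_1$ is of type F.
\end{proof}

\subsection{Disconnected graphs}

\begin{proposition}\label{disconnected}
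Suppose that $\Gamma$ is disconnected, and that $\Out(A_\Delta)$ is of type VF for each component $\Delta$. Then $\Out(A)$ is of type VF.
\end{proposition}
\begin{proof}
Write $A=G_1*\dots*G_n*F$, where the $G_i$ come from the components containing an edge and $F$ is free. The case $n=0$ is due to Culler and Vogtmann \cite{CV86}, so let $n\geq1$. Each $G_i$ is freely indecomposable, since the groups $A_e$ are and its graph is connected. The subgroup $\mathcal O\leq\Out(A)$ preserving the conjugacy class of each $G_i$ has finite index. It maps onto $\prod\Out(G_i)$, with kernel $N$ say.

We use the following facts from \cite[Sections 4 and 5]{GL07}. The group $N$ acts on a contractible complex, the spine of outer space, with finitely many orbits of simplices. The vertices are $A$-trees $T$ with trivial edge stabilisers, whose non-trivial vertex stabilisers are the conjugates of the $G_i$. The simplices are chains of collapses. In the stabiliser of $T$ in $N$, the finite index subgroup acting trivially on $T/A$ is the group of twists $\prod_iG_i^{d_i}/Z(G_i)$. Here $d_i$ is the valence of the vertex of $T/A$ carrying $G_i$, and $Z(G_i)$ is embedded diagonally. This group may have torsion, which we now remove.

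For each $i$ we choose a characteristic finite quotient $\bar G_i$ of $G_i$, of order at least $3$, such that the preimage $L_i$ of $Z(\bar G_i)$ has $L_i/Z(G_i)$ of type F. Unless $G_i$ comes from a single large edge, any such quotient will do. Indeed, $G_i$ is then centreless or right-angled, so $G_i/Z(G_i)$ is of type F. For a single large edge, $G_i/Z(G_i)$ is centreless and virtually free, with finitely many conjugacy classes of torsion elements. By residual finiteness, it has a characteristic finite quotient $\bar G_i$ in which no non-trivial torsion element becomes central. Then $L_i/Z(G_i)$ is free of finite rank.

The group $\bar A=\bar G_1*\dots*\bar G_n*F$ is virtually free, so $\Out(\bar A)$ is virtually torsion-free \cite{McC88,KV93}. There is a natural map $\mathcal O\to\Out(\bar A)$. Choose a finite index subgroup $\mathcal O_1\leq\mathcal O$ whose image in $\Out(\bar A)$ is torsion-free, and whose image in $\prod\Out(G_i)$ is of type F.

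Let $H$ be the stabiliser of a tree $T$ in $N\cap\mathcal O_1$. Its image in $\Out(\bar A)$ fixes the corresponding $\bar A$-tree, whose stabiliser is finite. So this image is trivial. Therefore $H$ acts trivially on $T/A$, and lies in the kernel of
$$\prod_iG_i^{d_i}/Z(G_i)\to\prod_i\bar G_i^{\,d_i}/Z(\bar G_i).$$
It follows that $H$ is a finite index subgroup of $\prod_iL_i^{d_i}/Z(G_i)$. Each factor is an extension with kernel $L_i^{d_i-1}$ and quotient $L_i/Z(G_i)$, so $H$ is of type F. The stabiliser of a simplex fixes it pointwise, and has finite index in the stabiliser of its largest tree. By Theorem \ref{geoghegan}, $N\cap\mathcal O_1$ is of type F. Hence so is $\mathcal O_1$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{introGenerators}]
Let $\Gamma$ be $2$-connected. By \cite{Ser89,Lau95}, the transvections and partial conjugations of $R$ generate a finite index subgroup of $\Out(R)$. This subgroup is infinite exactly when there is a transvection, or the star of some vertex separates $\widehat\Gamma$. By Lemma \ref{admissible}, the transvections are the maps in (1). The components of the complement of the star of $s$ in $\widehat\Gamma$ correspond to those of $\Gamma\setminus(\{s\}\cup s^\perp)$. Likewise, the components for $\hat z_e$ correspond to those of $\Gamma\setminus e$. Each partial conjugation satisfies (B2), since removing a star from the path $s,\hat z_e,t$ leaves it connected or empty. So it induces an automorphism of $A$ of the form (2) or (3). Theorem \ref{comparison} now gives the generating set, and the finiteness criterion for $2$-connected graphs.

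It remains to show that $\Out(A)$ is infinite for other graphs. If $v$ is an isolated vertex, or a leaf joined to $s$ by an edge of label $2$, then $v\mapsto vs$ (with any $s\neq v$ in the first case) has infinite order on the abelianisation. Assume there is no such $v$. If $\Gamma$ is disconnected, then $G_1/Z(G_1)$ or $\Out(G_1)$ is infinite, and the proof of Proposition \ref{disconnected} shows that $\Out(A)$ is infinite.

Otherwise, write $\Gamma=\Gamma_1\cup\Gamma_2$, with $\Gamma_1\cap\Gamma_2$ a separating vertex $s$. Consider the automorphism fixing $A_{\Gamma_1}$ and conjugating $A_{\Gamma_2}$ by $s^k$, where $k\neq0$. Suppose it equals $\iota_g$. For edges $e_i\subseteq\Gamma_i$ at $s$, we have $g\in Z(A_{e_1})\cap s^kZ(A_{e_2})$. By Lemma \ref{fixed}(3), $g\in\gen s$. So a non-trivial power of $s$ centralises some $A_{\Gamma_i}$. Then $\Gamma_i$ consists of leaves joined to $s$ by edges of label $2$, contrary to assumption.
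\end{proof}

\begin{proof}[Proof of Corollary \ref{introTits}]
Outer automorphism groups of right-angled Artin groups are residually finite \cite{CV11} and satisfy the Tits alternative \cite{Hor14}. By Theorem \ref{comparison}, both properties hold when $\Gamma$ is $2$-connected. The Tits alternative passes to subgroups, extensions and finite index overgroups. So Lemma \ref{filtration} gives it for connected graphs with a separating vertex, and it is clear for graphs with at most two vertices. Finally, Horbez proved that the outer automorphism group of a free product satisfies the Tits alternative if each Grushko factor and its outer automorphism group do \cite{Hor14}. The factors themselves satisfy it by \cite{Mar24}.
\end{proof}

\end{document}
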